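# The generalized Bernstein inequality for symplectic reflection algebras and other quantized symplectic singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\operatorname{GKdim}M\ge\frac12\operatorname{GKdim}(H/\operatorname{Ann}M)$ for every nonzero finitely generated module over every symplectic reflection algebra $H=H_{1,c}$. Gordon posed this problem in 2007, and the published solution relies on a theorem whose proof has since been found to contain a gap. Our proof also covers Cherednik algebras of varieties and quantized symplectic resolutions. For holonomic modules we prove equality over any filtered algebra with finitely many symplectic leaves, with no hypothesis on their fundamental groups. We deduce two properties of holonomic Cherednik modules expected by Bellamy, Etingof and Thompson.

## 1. Introduction

We work over $\mathbb C$. Ideals are two-sided. Call a filtered algebra $A=\bigcup_{i\ge0}A_i$ *admissible* if it comes with an integer $d>0$ and a finitely generated graded central subalgebra $R\subset\operatorname{gr}A$ such that:

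- $\operatorname{gr}A$ is a finite $R$-module;
- each $c\in R_i$ has a lift $\tilde c\in A_i$ with $[\tilde c,A_j]\subset A_{i+j-d}$ for all $j$, and $R$ is closed under the induced Poisson bracket of degree $-d$;
- $X=(\operatorname{Spec}R)_{\rm red}$ has finitely many symplectic leaves.

For a finitely generated module $M$, let $V(M)\subset X$ be the support of $\operatorname{gr}M$ for a good filtration. If $\dim A_0<\infty$, then $\dim V(M)=\operatorname{GKdim}M$. Following Losev [L2], $M$ is *holonomic* if $V(M)\cap L$ is isotropic for every leaf $L$. The *generalized Bernstein inequality* is
$$2\dim V(M)\ \ge\ \dim V(A/\operatorname{Ann}M).\tag{B}$$

### Previous results

Bernstein proved (B) for Weyl algebras. Gabber and Joseph proved the corresponding inequality for enveloping algebras of algebraic Lie algebras [KL, Ch. 9]. Ginzburg [Gi] showed that the variety of a primitive ideal is a leaf closure. Gordon [Go, §9, Problem 3] asked for (B) for the symplectic reflection algebras of [EG].

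Losev [L2, Theorem 1.1] stated (B) when all leaves have finite algebraic fundamental group and either $M$ is simple or the bimodule $A$ has finite length. He applied this to symplectic reflection algebras in [L3, §6]. In 2025 he announced that the proof of that theorem contains a gap; see [BET, §1.2].

Because of this gap, Bellamy, Etingof and Thompson [BET] prove finite length and the extension property for holonomic Cherednik modules only under a condition on $c$. Roughly, $c$ must be spherical on the factors of type $G(m,p,n)$ of each stabilizer and regular on the other factors. They expect the condition to be unnecessary.

### New results

We say that $A$ has *good slices* if its transverse slices come from admissible algebras having a smallest ideal of finite codimension (Definition 2.1).

**Theorem A.** *Let $A$ be admissible and let $M\neq0$ be a finitely generated module. In (1) and (2), assume that $M$ is holonomic or that $A$ has good slices.*

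1. *$V(A/\operatorname{Ann}M)$ is the union of the closures of the leaves meeting $V(M)$. Inequality (B) holds, with equality if $M$ is holonomic.*
2. *If $M$ is simple, then $V(A/\operatorname{Ann}M)=\overline L$ for one leaf $L$, and every irreducible component of $V(M)$ is the closure of a coisotropic subvariety of $L$.*
3. *If $A$ has good slices, then the bimodule $A$ has finite length. If the bimodule $A$ has finite length, then so does every holonomic module.*

**Theorem B.** *The following algebras have good slices.*

1. *Every symplectic reflection algebra $H_{1,c}(V,\Gamma)$.*
2. *Every Cherednik algebra $H_{\omega,c}(U,W)$ of a smooth affine variety $U$ with a finite group action, not necessarily faithful.*
3. *Every filtered quantization $A$ of a conical symplectic singularity $X$ such that the bimodule $A$ has finite length.*

Theorems A(1) and B(1) solve Gordon's problem. By a separate result of Losev [L2, Theorem 1.3], the hypothesis of B(3) holds for quantized conical symplectic resolutions.

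For holonomic modules, Theorem A goes beyond the statements of [L2]. It needs no assumption on fundamental groups, and part (1) needs no finite length assumption. In particular it covers all the quantum Hamiltonian reductions considered there, for which the fundamental group hypothesis was left open. We do not prove (B) for non-holonomic modules over an arbitrary admissible algebra.

**Theorem C.** *For all parameters $(\omega,c)$:*

1. *Holonomic modules over a sheaf of Cherednik algebras have finite length.*
2. *Let $U$ be affine, $H=H_{\omega,c}(U,W)$ and $f\in\mathbb C[U]^W$. Every simple holonomic $H[f^{-1}]$-module is the localization of a simple holonomic $H$-module.*

These are the two properties from which [BET] deduce preservation of holonomicity under melys morphisms, the classification of simple holonomic modules, and finite-dimensionality of Ext groups.

### Method

Thompson [T] compares two filtrations on a Cherednik algebra and shows that holonomicity along all leaves is decided by a dimension count at the generic points of $V(M)$. He takes (B) as an input. We use his argument for holonomicity in the proof of Theorem C(2), without using any result of [T] that depends on (B).

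To prove (B), we work at the generic point of one component of $V(M)$. There the slice algebra acts by endomorphisms of a module over a formal Weyl algebra. If the component is Lagrangian, the endomorphism ring has finite rank. In general it does not, and this is the main difficulty.

Section 4 overcomes it by comparing two filtrations on the slice algebra: its own, and the filtration by order of operators. A trace argument in the spirit of Gabber [Ga] shows that the slope between them is zero. Section 3 turns the resulting formal ideal into an ideal of $A$, using polynomial identities in place of finiteness of monodromy.

## 2. Local structure

Bold letters denote Rees objects. Thus $\mathbf A=\bigoplus A_i\hbar^i$, and $A$ is the degree zero part of $\mathbf A[\hbar^{-1}]$. Let $\mathsf{eu}$ be the grading derivation. For $c\in R_i$ put $\delta_c=\hbar^{-d}\operatorname{ad}(\hbar^i\tilde c)$.

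Call a finite $R$-module *Poisson* if it carries operators $\delta_c$ satisfying $\delta_c(fe)=\{c,f\}e+f\delta_c(e)$. Its annihilator is a Poisson ideal, so its support is a union of leaves. This applies to $V(I/I')$ for ideals $I'\subset I$ of $A$. For any two ideals, $V(A/II')=V(A/I)\cup V(A/I')$.

Let $L$ be a leaf of dimension $2m$, and let $P\subset R$ be the prime ideal of $\overline L$. Let $k\supset\mathbb C$ be a field and $y\in L(k)$. Let $\mathfrak m_y\subset k\otimes\mathbf A$ be the preimage of the ideal of $k\otimes\operatorname{gr}A$ generated by the maximal ideal of $y$. Write $\widehat{\mathbf A}_y$ for the $\mathfrak m_y$-adic completion. We use the following standard facts from Losev's appendix to [ES].

**(L1)** $\widehat{\mathbf A}_y$ is Noetherian and $\hbar$-torsion-free. Completion is exact on finitely generated modules.

**(L2)** $\widehat{\mathbf A}_y=\mathcal W\,\widehat\otimes_{k[[\hbar]]}\,\mathcal S$, where $\mathcal W=k[[u_1,\dots,u_{2m},\hbar]]$ is the formal Weyl algebra with $[u_i,u_j]=\hbar^d\omega_{ij}$. Modulo $\hbar$ this induces $\widehat R=R'[[u]]$, where $(R',\mathfrak m')$ is a complete local Poisson algebra and $P\widehat R=\mathfrak m'[[u]]$. The algebra $\mathcal S/\hbar$ is finite over $R'$. Elements of $R'$ have lifts $z\in\mathcal S$ with $[z,\mathcal S]\subset\hbar^d\mathcal S$.

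**(L3)** Call an ideal *saturated* if the quotient is $\hbar$-torsion-free. Every saturated ideal of $\widehat{\mathbf A}_y$ is $\mathcal W\widehat\otimes\mathcal J'$ for a saturated ideal $\mathcal J'\subset\mathcal S$.

The usual proofs work over any field of characteristic zero. For (L2), one lifts two functions whose bracket is nonzero at $y$ and corrects them by successive approximation so that $[u,v]=\hbar^d$. One splits them off by Taylor's formula and repeats. For (L3), a saturated ideal is closed and stable under the operators $\hbar^{-d}\operatorname{ad}u_i$, which span the partial derivatives.

Multiplying all filtration degrees and $d$ by a positive integer does not change any $V(M)$.

**Definition 2.1.** $A$ has *good slices* if at each closed point, after such a rescaling, (L2) can be chosen with $\mathcal S=\widehat{\mathbf B}$ and $R'=\widehat{R_B}$, where:

- $(B,R_B)$ is admissible with the same $d$, and $(R_B)_0=\mathbb C$;
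- the completions are taken at the origin;
- $B$ has a smallest ideal of finite codimension, possibly $B$ itself.

The next lemma is the argument of Etingof and Schedler [ES].

**Lemma 2.2.** *The quotient of $\mathcal S[\hbar^{-1}]$ by the span of its commutators is finite-dimensional over $k((\hbar))$. If $B$ is admissible and $c_i$ are homogeneous generators of $R_B$, then $\operatorname{gr}B/\sum_i\delta_{c_i}(\operatorname{gr}B)$ and $B/[B,B]$ are finite-dimensional.*

*Proof.* Let $E$ be $\mathcal S/\hbar$ or $\operatorname{gr}B$. Present $R'$ or $R_B$ as a quotient of a power series or polynomial ring $O$ in variables $c_1,\dots,c_n$. Let $\mathcal D$ be the ring of differential operators of $O$, and lift $\{c_i,\cdot\}$ to a vector field $\xi_i$.

Let $\mathcal M$ be the quotient of $E\otimes_O\mathcal D$ by the right submodule generated by all $\delta_{c_i}e\otimes1+e\otimes\xi_i$. Its characteristic variety lies over the support of $E$ and consists of covectors killed by the Poisson matrix. The locus where this matrix has rank at most $j$ has dimension at most $j$. This holds by finiteness of the number of leaves, and passes to completions and slices. So $\mathcal M$ is holonomic.

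Hence its top de Rham cohomology $\mathcal M\otimes_{\mathcal D}O=E/\sum\delta_{c_i}E$ is finite-dimensional. This is Bernstein's theorem for polynomials and van den Essen's theorem [Sw] for power series. The remaining assertions follow by $\hbar$-adic approximation and by induction on degree. ∎

**Lemma 2.3.** *Let $S$ be a Noetherian algebra over a field of characteristic zero with $\dim S/[S,S]<\infty$. Then every quotient satisfying a polynomial identity (PI) is finite-dimensional. Moreover, $S$ has finitely many maximal ideals of finite codimension.*

*Proof.* Let $D$ be a prime PI quotient with centre $Z$. By Posner's theorem, $D\otimes_Z\operatorname{Frac}Z$ is central simple. The reduced trace $D\to\operatorname{Frac}Z$ has finite-dimensional image, and this image contains $Z$. So $Z$ is a finite field extension of the ground field, and $D$ is finite-dimensional.

In any Noetherian quotient a product of prime ideals is zero, which gives the first assertion. For the second, distinct finite-dimensional simple quotients give linearly independent traces. ∎

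## 3. From formal ideals to ideals of $A$

**Proposition 3.1.** *Let $x\in L$ be a closed point. Let $\mathcal J=\mathcal W\widehat\otimes\mathcal J'$ be a proper, saturated, $\mathsf{eu}$-stable ideal of $\widehat{\mathbf A}_x$ such that $\Lambda=\mathcal S/\mathcal J'$ is finite over $\mathbb C[[\hbar]]$. Put $Q=\widehat{\mathbf A}_x/\mathcal J$ and $I=\ker(A\to Q[\hbar^{-1}])$. Then $V(A/I)=\overline L$.*

*Proof.* Filter $A/I$ by $F_j=\{a:\hbar^ja\in Q\}$, for $j\in\mathbb Z$. This filtration is exhaustive, separated and compatible with that of $A$. Let $G=\operatorname{gr}_F(A/I)$.

The $j$-th piece of $G$ embeds in the $j$-eigenspace of $\mathsf{eu}$ on $Q/\hbar Q$. Hence
$$0\ne G\subset Q/\hbar Q=\overline\Lambda[[u]],\qquad \overline\Lambda=\Lambda/\hbar\Lambda .$$
A power of $P$ kills $\overline\Lambda[[u]]$. Each element of $R\setminus P$ acts as a nonzero series in $\mathbb C[[u]]$ plus a nilpotent, hence injectively. So $P$ is the only associated prime of $G$.

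It suffices to show that $G$ is finite over $R$. Then $F$ is bounded below and good, so $V(A/I)=\operatorname{Supp}G=\overline L$.

**Step 1: it suffices to show that $G_P$ has finite length.** The elements of $\hbar^{-n}\mathbf A$ that map into $Q$ form a graded $\mathbf A$-submodule stable under the $\delta_c$. Its image $G^n$ in $Q/\hbar Q$ is a Poisson module, and $G=\bigcup_n G^n$.

If $G_P$ has finite length, then $G_P=G^{n_0}_P$ for some $n_0$. For $n\ge n_0$, the Poisson module $G^n/G^{n_0}$ is then supported in $\partial L=\overline L\setminus L$. Therefore
$$G\subset\Gamma(\operatorname{Spec}R\setminus\partial L,\ G^{n_0}).$$
Leaves have even dimension, so $\partial L$ has codimension at least two in $\overline L$. As in [Gi], this makes the right side finite over $R$. Indeed, the submodules of $G^{n_0}$ killed by powers of $P$ form a finite filtration whose quotients are torsion-free over $R/P$. These quotients embed in finite free modules, and regular functions on $L$ lie in the normalization of $R/P$.

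**Step 2: moving $x$ to the generic point.** Identify $\widehat{\mathcal O}_{L,x}=\mathbb C[[u]]$ with a new power series ring $O=\mathbb C[[t]]$. Put $K=\mathbb C(L)\subset K'=\operatorname{Frac}O$. The generic point of $L$ defines points $\eta\in L(K)$ and $\eta'\in L(K')$. We claim that there is an isomorphism
$$\widehat{\mathbf A}_{\eta'}\ \cong\ K'\,\widehat\otimes\,\widehat{\mathbf A}_x\tag{3.1}$$
sending $a\in\mathbf A$ to $a(u+t)$, where $a(u)$ is its expansion in (L2).

Let $\mathfrak i\subset O\otimes\mathbf A$ be the ideal defined, like $\mathfrak m_y$, by the $O$-point $R\to O$. Each $(O\otimes\mathbf A)/\mathfrak i^e$ is a finite $O$-module. It is therefore complete, and equals the corresponding quotient of $\widehat{\mathbf A}_x[[t]]$.

Modulo $\hbar$, the closure of $\mathfrak i$ is generated by $u-t$ and $\mathfrak m'$. So the automorphism $u\mapsto u+t$ of $\widehat{\mathbf A}_x[[t]]$ gives
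$$(O\otimes\mathbf A)/\mathfrak i^e\cong O\otimes(\mathbf A/\mathfrak m_x^e).$$
Tensoring with $K'$ and passing to the limit proves (3.1).

**Step 3: descent to $K$.** Choose a decomposition (L2) at $\eta$, over $K$, with coordinates $v_i$ and slice algebra $\mathcal S_K$. Extending scalars gives a decomposition at $\eta'$.

By (3.1), $Q'=K'\widehat\otimes Q$ is an $\hbar$-torsion-free quotient of $\widehat{\mathbf A}_{\eta'}$. By (L3), $Q'=\Lambda'[[v]]$ with the Weyl product, where $\Lambda'$ is a quotient of $K'\widehat\otimes_K\mathcal S_K$. A power of $P$ kills $Q'/\hbar Q'$. So $\Lambda'$ is finite and free over $K'[[\hbar]]$, and in particular is PI.

By Lemmas 2.2 and 2.3, the image $\Sigma$ of $\mathcal S_K[\hbar^{-1}]$ in $\Lambda'[\hbar^{-1}]$ is finite-dimensional over the smaller field $K((\hbar))$. Put $\Lambda^\sharp=\Sigma\cap\Lambda'$. Elements of $\Lambda^\sharp$ that are $K$-independent modulo $\hbar$ are $K((\hbar))$-independent. Hence $\dim_K\Lambda^\sharp/\hbar\Lambda^\sharp<\infty$.

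Consider the homomorphism $Q'\to K'\otimes\overline\Lambda$ given by setting $\hbar=0$ and then $u=0$. The $v_i$ map to central nilpotent elements. So the images of $\Lambda^\sharp$ and the $v_i$ generate a finite-dimensional $K$-algebra $T$.

If $a\in\mathbf A[\hbar^{-1}]$ maps into $Q$, then the coefficients of its expansion in $v$ lie in $\Sigma\cap\Lambda'$. Thus $G$ maps into $T$. This map is injective, because on $\overline\Lambda[[u]]$ it is the substitution $u\mapsto t$.

Finally, $c\in R$ acts on $T$ as its class $\bar c\in K$ plus a central nilpotent. Filter $T$ by powers of the ideal generated by these nilpotents. On each quotient $R$ acts through $K$. So $T$ has finite length over $R_P$, and so does $G_P$. ∎

## 4. The slope argument

**Proposition 4.1.** *Let $B$ be admissible with $(R_B)_0=\mathbb C$ and with a smallest ideal $J$ of finite codimension. Let $\mathcal W$ be any $\mathbb C[\hbar]$-algebra such that $\mathcal W/\hbar^d$ is commutative and local. Let $N$ be an $\hbar$-torsion-free, $\hbar$-adically separated $\mathcal W$-module such that $N/\hbar N$ has finite length $r>0$.*

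*Suppose that $B$ acts on $N[\hbar^{-1}]$ by $\mathcal W$-linear maps, with*
$$\hbar^jB_jN\subset N\ \text{ for all }j,\qquad \hbar^jB_jN\subset\hbar N\ \text{ for }j\gg0.$$
*Then $J$ acts by zero.*

*Proof.* For $b\in B$ put $\nu(b)=\sup\{n:bN\subset\hbar^nN\}$. Define the *slope* $\sigma$ as the infimum of those $s>0$ for which there is a constant $C$ with
$$\nu(b)\ge-sj-C\qquad\text{for all }j\text{ and all }b\in B_j.$$
Steps 1–3 show that $\sigma=0$.

Fix generators of $B$ lifting homogeneous generators of $\operatorname{gr}B$, of degrees at most $g$, where $g\ge1$. Then $B_j$ is spanned by words of degree at most $j$.

We will adjoin roots $z=\hbar^{1/q}$. A *lattice* is a $\mathcal W[z]$-module $N'$ with $N[z]\subset N'\subset\hbar^{-C}N[z]$ for some $C$. Since $N'/N[z]$ has finite length, the snake lemma shows that $N'/zN'$ has length $r$, independently of $q$ and $N'$.

**Step 1: a criterion for lowering the slope.** Let $0<\mu\le s$ lie in $\frac1q\mathbb Z$, and let $D\ge1$. Suppose that a lattice $N'$ satisfies, for every word $w$ of degree $i$,
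$$\hbar^{si}wN'\subset N',\qquad\text{and}\qquad \hbar^{si}wN'\subset\hbar^\mu N'\ \text{ if }i\ge D .$$
Then
$$\sigma\le s-\frac{\mu}{D+g}.\tag{4.1}$$
To see this, cut a word of degree $i$ into consecutive blocks with degrees in $[D,D+g)$ and a remainder of degree less than $D$. There are at least $i/(D+g)-1$ blocks. So $\nu(w)\ge-(s-\mu/(D+g))i-\mu-C$, which proves (4.1).

Taking $N'=N$ and $s=\mu=1$ gives $\sigma<1$.

**Step 2: matrices over a commutative ring.** Let $s\in(\sigma,1)$ be rational, and choose $q$ with $qs\in\mathbb Z$. Put
$$\mathbf B_s=\sum_j\mathbb C[z]\,\hbar^{sj}B_j,\qquad N_s=\mathbf B_s\,N[z].$$
Since $s>\sigma$, the module $N_s$ is a lattice.

The commutative local ring $\mathcal W[z]/\hbar^d$ acts on $N_s/\hbar^dN_s$ through an Artinian quotient. Choose a coefficient field $E\supset\mathbb C$ of that quotient, and put $T=E[z]/(\hbar^d)$. The $T$-module $N_s/\hbar^dN_s$ has $r$ generators and $E$-dimension $rqd$, so it is free of rank $r$. Since $B$ commutes with $\mathcal W$, we obtain a homomorphism
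$$\rho_s:\mathbf B_s\to\operatorname{Mat}_r(T).$$

**Step 3: traces force $\sigma=0$.** Let $c_i$ be homogeneous generators of $R_B$, of degrees $d_i$. By Lemma 2.2 there is $j_0\ge1$ such that every $b\in B_j$ with $j\ge j_0$ has the form
$$b=\sum_i[\tilde c_i,b_i]+b',\qquad b_i\in B_{j+d-d_i},\quad b'\in B_{j-1}.$$
Multiplying by $\hbar^{s(j+d)}$ gives an identity in $\mathbf B_s$:
$$\hbar^{sd}(\hbar^{sj}b)=\sum_i\big[\hbar^{sd_i}\tilde c_i,\ \hbar^{s(j+d-d_i)}b_i\big]+\hbar^{sd+s}\big(\hbar^{s(j-1)}b'\big).$$
Taking traces gives $\hbar^{sd}\operatorname{tr}\rho_s(\hbar^{sj}b)\in\hbar^{sd+s}T$. The annihilator of $\hbar^{sd}$ in $T$ is $\hbar^{(1-s)d}T$. Therefore
$$\operatorname{tr}\rho_s(\hbar^{sj}b)\in\hbar^{\mu}T,\qquad \mu=\min\{s,(1-s)d\}.$$

Let $\mathfrak n$ be the image in $\operatorname{Mat}_r(T/\hbar^\mu)$ of the ideal $\sum_{j\ge j_0}\mathbb C[z]\hbar^{sj}B_j$ of $\mathbf B_s$. All positive powers of any $a\in\mathfrak n$ have trace zero. By Newton's identities and the Cayley–Hamilton theorem, $a^r=0$. The Nagata–Higman theorem now gives $\mathfrak n^{2^r}=0$.

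A word of degree at least $D=2^r(j_0+g)$ contains $2^r$ consecutive blocks of degree at least $j_0$. So Step 1 applies to $N_s$ and gives
$$\sigma\le s-\frac{\min\{s,(1-s)d\}}{D+g}.$$
The number $D$ does not depend on $s$. Letting $s$ decrease to $\sigma$, we get $\min\{\sigma,(1-\sigma)d\}\le0$. Since $\sigma<1$, it follows that $\sigma=0$.

**Step 4: $J$ acts by zero.** Let $J_r\subset B$ be the ideal generated by the values of the standard polynomial $\operatorname{St}_{2r}$. It has finite codimension by Lemmas 2.2 and 2.3, so $J\subset J_r$. Also $J^2=J$, because $J^2$ has finite codimension.

Choose generators $f_1,\dots,f_l$ of $J$ as a left ideal. Since $J=J^2$, we can write
$$f_i=\sum_jh_{ij}f_j,\qquad h_{ij}\in J.$$
Each $h_{ij}$ is a finite sum of terms $a\operatorname{St}_{2r}(b_1,\dots,b_{2r})a'$. Let $e\ge1$ bound the sum of the degrees of $a,b_1,\dots,b_{2r},a'$ in all these terms.

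Since $\sigma=0$, Step 2 applies to any positive rational $s<\min\{1,d/e\}$. The Amitsur–Levitzki theorem gives $\rho_s(\hbar^{se}h_{ij})=0$. Thus $h_{ij}N_s\subset\hbar^{d-se}N_s$, with $d-se>0$.

Consequently, if all $f_jN_s$ lie in $\hbar^aN_s$, then they all lie in $\hbar^{a+d-se}N_s$. Iterating and using separatedness gives $f_jN_s=0$ for every $j$. ∎

## 5. Proof of Theorem A

**Theorem 5.1.** *Let $Y$ be an irreducible component of $V(M)$, and let $L$ be the leaf containing its generic point. Then $Y\cap L$ is coisotropic in $L$. If $2\dim Y=\dim L$, or if $A$ has good slices, there is an ideal $I\subset A$ with*
$$V(A/I)=\overline L\qquad\text{and}\qquad Y\not\subset V(IM).$$

*Proof.* Choose a good filtration on $M$. Choose a smooth closed point $x\in Y\cap L$ lying on the variety of no associated prime of $\operatorname{gr}M$ other than that of $Y$. Let $N$ be the completion of $\mathbf M$ at $x$. It is nonzero and $\hbar$-torsion-free.

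A power of $P$ kills $N/\hbar N$. So $N/\hbar N$ is finite over $\mathbb C[[u]]$, and $N$ is finite over $\mathcal W$. The only associated prime of $N/\hbar N$ in $\mathbb C[[u]]$ is the ideal $\mathfrak p$ of the formal germ of $Y$.

Apply Gabber's involutivity theorem [Ga] to the module $N/\hbar^{2d}N$ over $\mathcal W/\hbar^{2d}$, with square-zero parameter $\hbar^d$. It gives $\{\mathfrak p,\mathfrak p\}\subset\mathfrak p$. Hence $Y\cap L$ is coisotropic.

We claim that in both cases the image $\Lambda$ of $\mathcal S$ in $\operatorname{End}_{\mathcal W}(N)$ is finite over $\mathbb C[[\hbar]]$.

*Suppose that $2\dim Y=\dim L$.* Choose linear Darboux coordinates $u=(q,p)$ such that the $q_i$ restrict to coordinates on the germ of $Y$. Then $N/\hbar N$ is finite and torsion-free over $\mathbb C[[q]]$. Hence $N$ is finite and torsion-free over the commutative ring $\mathbb C[[q,\hbar]]$.

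The operators $\hbar^{-d}p_i$ define a connection on the resulting finite-dimensional vector space over $\operatorname{Frac}\mathbb C[[q,\hbar]]$. Elements of $\Lambda$ are horizontal endomorphisms. The field of constants is $\mathbb C((\hbar))$, and horizontal vectors that are independent over the constants are independent over the whole field. So $\Lambda$ has finite rank. Being torsion-free and $\hbar$-adically complete, it is finite over $\mathbb C[[\hbar]]$.

*Suppose that $A$ has good slices.* Take $\mathcal S=\widehat{\mathbf B}$. The preimage $\Omega$ of $\mathbb C[[u]]\setminus\mathfrak p$ is an Ore set in each $\mathcal W/\hbar^n$, since its elements are ad-nilpotent. Put
$$\mathcal W'=\varprojlim\Omega^{-1}(\mathcal W/\hbar^n),\qquad N'=\varprojlim\Omega^{-1}(N/\hbar^nN).$$
Then $\mathcal W'/\hbar^d$ is commutative and local. The module $N'$ is torsion-free and separated, and $N'/\hbar N'=(N/\hbar N)_{\mathfrak p}$ has finite length. The map $N\to N'$ is injective, since it is injective modulo $\hbar$.

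The action of $\mathbf B$ extends to $N'$ and commutes with $\mathcal W'$. A power of $\mathfrak m'$ kills $N'/\hbar N'$, and therefore so does $(\operatorname{gr}B)_j$ for $j\gg0$. By Proposition 4.1, $J$ acts by zero. So $\Lambda$ is a quotient of the completed Rees algebra of $B/J$. This proves the claim.

The annihilator $\mathcal J$ of $N$ in $\widehat{\mathbf A}_x$ is proper and saturated. It is $\mathsf{eu}$-stable, because the grading operator of $\mathbf M$ extends continuously to $N$. Proposition 3.1 gives an ideal $I$ with $V(A/I)=\overline L$ that kills $N[\hbar^{-1}]$.

Give $IM$ the induced filtration. Its Rees module maps to zero in $N$, so by exactness its completion at $x$ vanishes. Thus $x\notin V(IM)$. ∎

If $M$ is holonomic, then $Y\cap L$ is both isotropic and coisotropic, so $2\dim Y=\dim L$. Thus Theorem 5.1 applies under either hypothesis of Theorem A.

**Proof of A(1).** The variety $V(A/\operatorname{Ann}M)$ is a closed union of leaves containing $V(M)$. This gives one inclusion.

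For the other inclusion and for (B), use Noetherian induction on $V(M)$. Take $Y,L,I$ as in Theorem 5.1, and put $I'=\operatorname{Ann}(IM)$. Since $I'IM=0$,
$$V(A/\operatorname{Ann}M)\subset V(A/I')\cup\overline L .$$
We have $\dim L\le2\dim Y$ and $V(IM)\subsetneq V(M)$. Either $IM=0$ or the induction hypothesis applies to $IM$, and both assertions follow.

If $M$ is holonomic, choose $Y$ of maximal dimension. Then $2\dim V(M)=\dim L\le\dim V(A/\operatorname{Ann}M)$, which gives equality.

**Proof of A(2).** For any component $Y$ we have $IM\ne M$, so $IM=0$. Hence $V(A/\operatorname{Ann}M)=\overline L$. In particular $L$ does not depend on $Y$.

**Proof of A(3).** The modules and bimodules in question are Noetherian, so it suffices to treat a descending chain $M_1\supset M_2\supset\cdots$. Choose a minimal closed union of leaves $Z$ such that, for some $i$, we have $V(M_i/M_n)\subset Z$ for all $n\ge i$. Renumber so that $i=1$.

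We must show that $Z$ is empty. Otherwise choose a leaf $L$ open in $Z$. We will show that $V(M_i/M_n)\cap L=\emptyset$ for $n\ge i\gg0$, contradicting minimality.

*Ideals, when $A$ has good slices.* Complete at $x\in L$, and write the completed Rees ideals as $\mathcal W\widehat\otimes\mathcal J_n$. Each $\mathcal J_1/\mathcal J_n$ is torsion-free, and modulo $\hbar$ it is killed by a power of $\mathfrak m'$. So it is finite and free over $\mathbb C[[\hbar]]$.

Thus $B$ acts on $(\mathcal J_1/\mathcal J_n)[\hbar^{-1}]$ through a PI quotient. By Lemma 2.3, $J$ acts by zero. If $\mathcal J_1$ has $l$ generators as a left ideal, the rank of $\mathcal J_1/\mathcal J_n$ is therefore at most $l\dim B/J$. So the saturated ideals $\mathcal J_n$ stabilize. For $n\ge i\gg0$, the union of leaves $V(M_i/M_n)$ then misses $x$, and hence misses $L$.

*Holonomic modules, when the bimodule $A$ has finite length.* There is a smallest ideal $I$ with $V(A/I)\subset Z$. By (1), it kills every $M_1/M_n$. Dividing the chain by $IM_1$, we may assume that $V(M_1)\subset Z$.

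Let $\dim L=2m$. Then $V(M_1)\cap L$ has dimension at most $m$, and the multiplicities of the $M_n$ along its $m$-dimensional components stabilize. So $V(M_i/M_n)\cap L$ has dimension less than $m$ for $n\ge i\gg0$. This set is open in $V(M_i/M_n)$. By the coisotropy in Theorem 5.1, it is empty. ∎

## 6. Proof of Theorem B

### 6.1. Symplectic reflection algebras

Let $\Gamma\subset Sp(V)$ be finite. The algebra $H=H_{1,c}(V,\Gamma)$ is the quotient of $TV\rtimes\Gamma$ by the relations
$$[u,v]=\omega(u,v)+\sum_sc(s)\,\omega_s(u,v)\,s .$$
Here $s$ runs over symplectic reflections, and $\omega_s$ is $\omega$ composed with the projection to $\operatorname{im}(1-s)$. This algebra is admissible with $d=2$ and $R=(SV)^\Gamma$ [EG].

Losev's completion theorem [L1, Theorem 1.2.1] identifies the completion of $\mathbf H$ at the image of $b\in V^*$ with a matrix algebra over the completion of $\mathbf H(V,\Gamma_b)$ at $0$. Write $V=V^{\Gamma_b}\oplus V_+$. We obtain (L2) with
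$$B=\operatorname{Mat}_{|\Gamma/\Gamma_b|}\big(H_{1,c}(V_+,\Gamma_b)\big).$$
So B(1) follows from the next lemma. Its statement appears in [L3, §6]. We give a proof independent of [L2].

**Lemma 6.1.** *$H$ has a smallest ideal of finite codimension.*

*Proof.* Let $U_1,\dots,U_l$ be the finite-dimensional simple modules, which are finite in number by Lemmas 2.2 and 2.3. Let $I$ be the intersection of their annihilators. Every ideal of finite codimension contains a power of $I$, so it suffices to bound $\dim H/I^n$. Suppose that it is unbounded.

Define all the data over a finitely generated subring $D\subset\mathbb C$ containing $1/(2|\Gamma|)$. Enlarge $D$ so that $\omega$ is unimodular and $H_D\to\prod\operatorname{End}_D(U_{i,D})$ is onto. Specialize $D$ to $k=\overline{\mathbb F}_p$, with $p$ large. The $D$-modules $H_D/I_D^n$ are finite, so by semicontinuity $\dim H_k/I_k^n$ is also unbounded.

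By a theorem of Etingof ([BFG, Appendix]; see also [BC]), $H_k$ is finite over its centre $Z$, which is then finitely generated. Let $\widehat Z$ be the completion of $Z$ at $Z\cap I_k$. The algebra $\widehat H=\varprojlim H_k/I_k^n$ is finite over $\widehat Z$ and infinite-dimensional over $k$.

Normalizing a curve in its support gives a finite map $\widehat Z\to k[[t]]$ such that
$$E=(\widehat H\otimes_{\widehat Z}k[[t]])/\text{torsion}$$
is nonzero and free of finite rank over $k[[t]]$. All composition factors of $E/tE$ are among the $U_{i,k}$. Let $m_i$ be their multiplicities, and put $U=\bigoplus U_i^{m_i}\neq0$.

Some $z\in Z\cap I_k$ has nonzero image in $k[[t]]$. It kills $U_k$, so $\operatorname{Ext}^*_{H_k}(U_k,E)$ is torsion. By the Koszul resolution, these groups are computed by a complex of finite free $k[[t]]$-modules $\operatorname{Hom}_\Gamma(\Lambda^jV\otimes U_k,E)$. The alternating sum of their ranks is therefore zero. Since $p\nmid|\Gamma|$, this gives the characteristic zero identity
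$$0=\sum_j(-1)^j\dim\operatorname{Hom}_\Gamma(\Lambda^jV\otimes U,U)=\frac1{|\Gamma|}\sum_{g\in\Gamma}\det(1-g)\,|\operatorname{tr}_Ug|^2 .$$
A symplectic transformation of finite order has $\det(1-g)\ge0$. Hence $\operatorname{tr}_Ug=0$ whenever $V^g=0$.

If $V^g\neq0$, choose $u,v\in V^g$ with $\omega(u,v)=1$. Since $[u,v]g=[u,vg]$,
$$0=\operatorname{tr}_Ug+\sum_sc(s)\,\omega_s(u,v)\operatorname{tr}_U(sg).$$
If $\omega_s(u,v)\ne0$, then $V^g$ projects onto the plane $\operatorname{im}(1-s)$. So $\operatorname{im}(1-s)\cap\operatorname{im}(1-g)=0$, and $V^{sg}=V^s\cap V^g$ is smaller than $V^g$. Induction on $\dim V^g$ gives $\operatorname{tr}_Ug=0$ for every $g$. For $g=1$ this contradicts $U\ne0$. ∎

### 6.2. Cherednik algebras of varieties

Put Dunkl operators in degree $2$, and functions and $W$ in degree $0$. By the PBW theorem [E], $H_{\omega,c}(U,W)$ is admissible with $d=2$ and $R=\mathbb C[T^*U]^W$.

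Let $(b,\xi)\in T^*U$ and $\mathfrak h=T_bU$. On the formal neighbourhood of $b$, the action of $W_b$ is linearizable and the twist is equivariantly trivial. The completion of the algebra along $Wb$ is therefore, as a filtered algebra, a matrix algebra over the completed rational Cherednik algebra $H_c(W_b,\mathfrak h)$. See [E], [BE, Theorem 3.2] and [T, §4.6]. The formulas for this isomorphism do not use faithfulness.

Consider the three filtrations of $H_c(W_b,\mathfrak h)$ in which $(\mathfrak h^*,\mathfrak h)$ have degrees $(0,2)$, $(2,0)$ and $(1,1)$. They have the same Rees algebra as ungraded $\mathbb C[\hbar]$-algebras. Using the second filtration, apply the isomorphism of [BE] again, at $\xi$. Using the third, we obtain (L2) with $B$ a matrix algebra over $H'=H_c(W',\mathfrak h/\mathfrak h^{W'})$, where $W'=W_{(b,\xi)}$.

The algebra $H'$ has finitely many finite-dimensional simple modules. So the eigenvalues of its Euler element on all finite-dimensional modules lie in one finite set. The generators $x$ raise eigenvalues by $1$, and the generators $y$ lower them by $1$. Hence, for some $n$, all monomials of degree $n$ in the $x$'s alone or in the $y$'s alone kill every finite-dimensional module. By PBW they generate an ideal of finite codimension, which is the smallest one. This proves B(2).

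### 6.3. Conical symplectic singularities

Here $\operatorname{gr}A=R=\mathbb C[X]$. Symplectic singularities have finitely many leaves [Ka]. We use two further results, in this subsection only.

- Kaledin's conjecture, proved by Xu and Zhuang [XZ, Theorem 6.2]: the formal germ of a symplectic singularity, with its symplectic form, is isomorphic to the germ of a conical symplectic singularity $X_0$ at its vertex.
- Every Poisson derivation of $\mathbb C[X_0]$ is Hamiltonian [L4, §2].

**Constructing $B$.** Fix $x\in X$ and choose $X_0$ as above. Rescale both gradings so that both brackets have degree $-d$. Let $\xi$ be the Euler derivation of $X_0$. Then $\xi-\mathsf{eu}$ is a Poisson derivation of $\widehat{\mathcal O}_{X,x}$. Treating its $\xi$-homogeneous components separately, we find $h$ with $\xi-\mathsf{eu}=\{h,\cdot\}$.

Lift $h$ to $\tilde h\in\widehat{\mathbf A}_x$, and put $\Delta=\mathsf{eu}+\hbar^{-d}\operatorname{ad}\tilde h$. This derivation lifts $\xi$ and satisfies $\Delta\hbar=\hbar$. Its eigenvalues on $\mathfrak m_x/\mathfrak m_x^2$ are positive integers. So the direct sum of its generalized eigenspaces is a graded algebra $\mathbf B'$ with completion $\widehat{\mathbf A}_x$ and with $\mathbf B'/\hbar=\mathbb C[X_0]$. It is the Rees algebra of a filtered algebra $B'$.

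If the bracket is nonzero at the vertex, choose homogeneous $u,v\in\mathbf B'$ of positive degrees whose bracket there is $1$. Their degrees sum to $d$, so $[u,v]=\hbar^d$ exactly. The operators $\hbar^{-d}\operatorname{ad}u$ and $\hbar^{-d}\operatorname{ad}v$ have negative degree and are therefore locally nilpotent. So $u,v$ split off a Weyl algebra.

Repeating this, we get $B'=\mathsf W\otimes B$, where $\mathsf W$ is a Weyl algebra and $B$ is admissible with $B_0=\mathbb C$. This gives (L2) with $\mathcal S=\widehat{\mathbf B}$.

**The smallest ideal.** Let $J_0$ be the intersection of the finitely many maximal ideals of finite codimension in $B$. We may assume that $J_0\ne B$. It suffices to bound $\dim B/J_0^n$.

The ideal $\mathsf W\otimes J_0$ is the intersection of all maximal ideals of $B'$ whose variety is the leaf through the vertex. So it is preserved by filtered automorphisms that act trivially on $\operatorname{gr}B'$. The nilpotent part of $\Delta$ exponentiates to a one-parameter group of such automorphisms. Thus $\mathcal J=\mathcal W\widehat\otimes\widehat{\mathbf J}_0$ is $\Delta$-stable. Being saturated, it is also stable under $\hbar^{-d}\operatorname{ad}\tilde h$, and hence under $\mathsf{eu}$.

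Proposition 3.1 gives an ideal $I\subset A$ with $\mathbf I\subset\mathcal J$ and $V(A/I)=\overline L$. Since the bimodule $A$ has finite length, the powers of $I$ stabilize at an ideal $I_\infty$.

For every $n$, the completion of $\operatorname{gr}(A/I_\infty)$ at $x$ surjects onto $\operatorname{gr}(B/J_0^n)[[u]]$. This completion is a finite $\mathbb C[[u]]$-module independent of $n$. So $\dim B/J_0^n$ is bounded, which proves B(3). ∎

## 7. Proof of Theorem C

Part (1) follows from Theorems A(3) and B(2), applied to a finite cover by $W$-stable affine open sets.

For (2), we may assume that $U$ has pure dimension $n$. Let $M$ be a simple holonomic module over $H_f=H[f^{-1}]$. Put $m=\dim V(M)$ and $j=2n-m$.

Since $\operatorname{gr}H=\mathbb C[T^*U]\rtimes W$, the algebra $H$ is Auslander regular, and a nonzero finitely generated module $N$ has grade $2n-\dim V(N)$. The same holds for $H_f$. See [Bj] and compare [T, Proposition 2.1].

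Choose a nonzero finitely generated $H$-submodule $N_1\subset M$, and set
$$N_2=\operatorname{Ext}^j_{H^{\rm op}}\big(\operatorname{Ext}^j_H(N_1,H),H\big).$$
The Auslander condition gives $\dim V(N_2)\le m$. The localization $N_2[f^{-1}]$ is the corresponding double Ext module of $M$. It contains $M$, because $M$ is simple and hence pure of grade $j$ [Bj]. Intersecting $M$ with the image of $N_2$, we obtain a nonzero finitely generated $H$-submodule $N\subset M$ with $\dim V(N)\le m$. Among all such submodules, choose $N$ with $V(N)$ minimal.

Let $Y$ be a component of $V(N)$, and take $L$ and $I$ from Theorem 5.1. Minimality forces $IN=0$. Since $H_f$ is an Ore localization of a Noetherian ring, $IH_f=H_fI$. So $I$ kills $M=H_fN$. By Theorem A(1) and coisotropy,
$$2m=\dim V(H_f/\operatorname{Ann}M)\le\dim L\le2\dim Y\le2m .$$
Thus $Y\cap L$ is Lagrangian in $L$.

We finish with Thompson's argument [T, §3.3]. The preimage of $Y$ in $T^*U$ is the closure of an isotropic subvariety. So all its subvarieties are isotropic [CG, Proposition 1.3.30], and $Y$ meets every leaf in an isotropic subvariety. Hence $N$ is holonomic.

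By (1), $N$ has a simple submodule $N'$. It is holonomic, and $N'[f^{-1}]=M$ because $M$ is simple. ∎
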